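\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vx}[1]{\langle #1\rangle}

\title{The distance exponent of mated-CRT maps\\ and its phase transition at pure gravity}
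\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent $\chi$, introduced by Gwynne, Holden and Sun, for the diameter of the planar map built from $n$ consecutive steps of a mating-of-trees encoding. It equals $1/d_\gamma$ for $\gamma\le\sqrt{8/3}$, where $d_\gamma$ is the dimension of $\gamma$-Liouville quantum gravity, and it equals $1-2/\gamma^2$ for $\gamma\ge\sqrt{8/3}$. For $\gamma>\sqrt{8/3}$ we also find the Gromov--Hausdorff scaling limit of the finite mated-CRT map. It is a segment whose length has an explicit law.

The upper bound uses only weak convergence of the encoding walk to Brownian motion, so it also applies to the non-Markovian walk of Sheffield's bijection. We deduce exact diameter and volume growth exponents for the one-sided critical Fortuin--Kasteleyn maps with $q\in(1,4)$. For FK-Ising these are $1/3$ and $3$.
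\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A mating-of-trees bijection builds a random planar map step by step from a two-dimensional walk. The natural finite pieces of such a map are those built from $n$ consecutive steps. Disjoint time intervals give independent pieces, which makes them accessible to subadditivity and to strong approximation.

Gwynne, Holden and Sun~\cite{GHS19,GHS20} showed that the diameter of such a piece, in its own graph metric, is governed by an exponent $\chi=\chi(\gamma)$. Here $\gamma\in(0,2)$ is the parameter of the associated Liouville quantum gravity (LQG) surface. They left the value of $\chi$ open. We prove that
\begin{equation}\label{eqn-answer}
\chi(\gamma)=\begin{cases}1/d_\gamma, & 0<\gamma\le\sqrt{8/3},\\[2pt] 1-2/\gamma^2, & \sqrt{8/3}\le\gamma<2,\end{cases}
\end{equation}
where $d_\gamma$ is the Hausdorff dimension of the $\gamma$-LQG metric. Up to the pure gravity value $\gamma=\sqrt{8/3}$, distances inside a piece therefore have the same exponent as distances in the whole map. Above this value they are determined by cut points, and we compute the full scaling limit.

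The proof of the upper bound does not construct short paths in the map. If the diameter grew faster than~\eqref{eqn-answer} allows, then along well-chosen scales the distance from a vertex would converge to a non-constant H\"older function of time. This function would take equal values at any two times identified in either of the two limiting trees. We prove that no such function exists, by showing that its range would have Lebesgue measure zero. The argument needs no rate of convergence for the walk. In particular it does not need the strong coupling asked for in~\cite[Question 4.1]{GHS20}.

We do not compute $d_\gamma$, so~\eqref{eqn-answer} is explicit only for $\gamma\ge\sqrt{8/3}$. For $\gamma\le\sqrt{8/3}$ we obtain exponents but no scaling limit.

The remainder of this section gives definitions, context and statements. Section~\ref{sec-holder} proves the result on H\"older functions, and Section~\ref{sec-compact} deduces the upper bound for graph distances. Section~\ref{sec-thin} treats the scaling limit, and Section~\ref{sec-exponents} completes the proofs of the exponent theorems. Section~\ref{sec-questions} lists some questions.

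\subsection{Background and context}

\subsubsection{Graphs encoded by walks}

Fix $\gamma\in(0,2)$. Let $Z=(L,R)$ be a two-sided planar Brownian motion whose coordinates are standard and have correlation $-\cos(\pi\gamma^2/4)$. A pair of times $x\le y$ is an \emph{$L$-chord} if
\[
L_x=L_y=\min_{[x,y]}L .
\]
We define $R$-chords in the same way, and a \emph{chord} is a pair of either kind. The case $x=y$ is allowed. If $x\ne y$, each of $x,y$ is a \emph{partner} of the other. The \emph{mated-CRT map} $\cG$ has vertex set $\Z$, and $i\neq j$ are adjacent when some chord has one end in $[i-1,i]$ and the other in $[j-1,j]$.

The discrete counterpart, as in~\cite[Section 2]{GHS20}, is the graph $\cH$ of a walk $\cZ=(\cL,\cR):\Z\to\R^2$. In $\cH$, integers $i<j$ are adjacent if $j=i+1$, or if
\begin{equation}\label{eqn-H}
\cL_{i-1}\vee\cL_j<\min_{i\le k<j}\cL_k ,
\end{equation}
or if~\eqref{eqn-H} holds for $\cR$.

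One important case is the walk in Sheffield's encoding~\cite{She16} of the infinite critical Fortuin--Kasteleyn (FK) map. There $\gamma\in(\sqrt2,2)$ and $q=2+2\cos(\pi\gamma^2/2)$. The map is encoded by an i.i.d.\ word of burgers and orders, and $\cZ$ records the net numbers of the two kinds of burger. The graph $\cH$ joins consecutive letters, and joins each burger to the order which consumes it. It is the adjacency graph of the triangles in the bijection. The increments of $\cZ$ are dependent, but $\cZ$ converges to a multiple of $Z$ under diffusive scaling~\cite{She16}.

\subsubsection{Distance exponents}

Ding and Gwynne~\cite{DG20} proved that almost surely the ball of radius $r$ about a fixed vertex of $\cG$ has $r^{d_\gamma+o(1)}$ vertices. They also proved that $d_\gamma$ is strictly increasing in $\gamma$. The only known value is $d_{\sqrt{8/3}}=4$; see~\cite{CC26} for recent bounds. Gromov--Hausdorff convergence to LQG for spherical FK and tree-weighted maps is the subject of the recent preprint~\cite{OAI26}. In these results, paths may use the whole map.

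The exponent $\chi$ concerns paths confined to a time interval. Write $\cG[1,n]$ for the subgraph induced by $\{1,\dots,n\}$. It is shown in~\cite{GHS19} that
\[
\chi=\lim_{n\to\infty}\frac{\log\E[\diam\cG[1,n]]}{\log n}
\]
exists and lies in $[1-2/\gamma^2,\,1/2]$, the lower bound coming from cut points. The authors conjectured that $\chi=1/d_\gamma$ for $\gamma\le\sqrt2$, and that this equality breaks down at some larger value of $\gamma$. Gwynne and Pfeffer~\cite{GP21} settled the case $\gamma=\sqrt2$. B\"aumler and Hutchcroft~\cite{BH26} have since proved the existence of such exponents for general self-similar quotients of the line. Exact exponents are also known for certain \emph{directed} distances; see~\cite{BGW26}.

\subsection{Basic notation}\label{sec-notation}

Throughout, we write
\[
d=d_\gamma,\qquad \beta=1-\frac2{\gamma^2},\qquad \alpha=\max\{1/d,\ \beta\}.
\]
The function $1/d_\gamma$ is decreasing, $\beta$ is increasing, and both equal $1/4$ at $\gamma=\sqrt{8/3}$. Hence $\alpha$ is the right side of~\eqref{eqn-answer}.

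For a graph $H$ on $\Z$, we let $H[a,b]$ be the subgraph induced by $[a,b]\cap\Z$, with its own graph metric. The \emph{one-sided graph} is $H^+=H[1,\infty)$, and $B_r(H^+)$ is its ball of radius $r$ about the vertex $1$. For $t\ge0$ we put $\vx t=\max\{\lceil t\rceil,1\}$. A subset of $\R$ is \emph{null} if it has Lebesgue measure zero.

The set of \emph{forward cut times} is
\[
\cC=\Big\{t\ge0: L_t=\min_{[0,t]}L\ \text{ and }\ R_t=\min_{[0,t]}R\Big\}.
\]
After a linear change of coordinates, these are cone times of a standard planar Brownian motion, for a cone of angle $\pi\gamma^2/4$. If $\gamma\le\sqrt2$, then $\cC=\{0\}$. If $\gamma>\sqrt2$, then $\cC$ is the closed range of a $\beta$-stable subordinator $\tau$ and has Hausdorff dimension $\beta$; see~\cite{Eva85,LG87}. In that case $\tau$ is the inverse of the local time $\ell$ on $\cC$, and we normalize so that $\E[e^{-\lambda\tau_1}]=e^{-\lambda^\beta}$.

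The set $\cC'$ of \emph{backward cut times} consists of those $t\in[0,1]$ at which both coordinates attain their minima over $[t,1]$. We put $\cK=(\cC\cap[0,1])\cup\cC'$.

\subsection{Main results}

\begin{thm}\label{thm-chi}
For every $\gamma\in(0,2)$ we have $\chi=\alpha$. Moreover, almost surely
\begin{equation}\label{eqn-as}
\diam\cG[1,n]=n^{\alpha+o(1)}\qquad\text{and}\qquad \#B_r(\cG^+)=r^{1/\alpha+o(1)} .
\end{equation}
\end{thm}

Thus the growth exponent of the one-sided map increases to $4$ as $\gamma$ increases to $\sqrt{8/3}$, and then decreases to $2$. In the second regime there is no correction to the power law.

\begin{thm}\label{thm-limit}
Let $\gamma\in(\sqrt{8/3},2)$. There is a constant $c=c(\gamma)\in(0,\infty)$ such that $\cG[1,n]$, with distances divided by $cn^\beta$, converges in law in the Gromov--Hausdorff topology to a segment $[0,\Lambda]$. For every integer $k\ge1$,
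\[
\lim_{n\to\infty}\E\bigg[\Big(\frac{\diam\cG[1,n]}{cn^\beta}\Big)^k\bigg]=\E[\Lambda^k]=\frac{(k+1)!}{\Gamma(1+k\beta)},
\]
and these moments determine the law of $\Lambda$.
\end{thm}

We next turn to combinatorial maps.

\begin{thm}\label{thm-maps}
\leavevmode
\begin{enumerate}
\item Let $M_n$ be the finite maps defined in~\cite[Section 1.4]{GHS20} for the spanning-tree-decorated map, the percolated UIPT, the bipolar-oriented maps, or the Schnyder-wood-decorated map. Then $\log\diam(M_n)/\log n\to1/d_\gamma$ in probability.
\item Suppose $\cZ$ has i.i.d.\ centered increments with an exponential moment and correlation $-\cos(\pi\gamma^2/4)$. Then $\log\diam\cH[1,n]/\log n\to\alpha$ in probability.
\item Let $\cH$ be the graph of the critical FK map with $q\in(1,4)$. Then almost surely
\[
\diam\cH[1,n]=n^{1-2/\gamma^2+o(1)}\qquad\text{and}\qquad\#B_r(\cH^+)=r^{\gamma^2/(\gamma^2-2)+o(1)} .
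\]
\end{enumerate}
\end{thm}

The Gessel walk and the FK-Ising model both have $\gamma=\sqrt3$, so their diameter exponent is $1/3$.

\subsection{An upper bound without strong coupling}

All of our upper bounds on the diameter exponent come from one general statement.

\begin{defn}\label{def-adm}
A random graph $H$ on $\Z$ which contains every edge $\{i,i+1\}$ is \emph{$\gamma$-admissible} if the following conditions hold.
\begin{enumerate}
\item[(a)] Its law is translation invariant, and the subgraphs induced by disjoint intervals are independent.
\item[(b)] It is coupled with a continuous process $\cZ:[0,\infty)\to\R^2$ such that $n^{-1/2}\cZ_{n\cdot}$ converges in law, locally uniformly, to $Z|_{[0,\infty)}$.
\item[(c)] Suppose $0<x<y$ are not integers, and some coordinate of $\cZ$ takes the same value at $x$ and $y$ and strictly larger values in between. Then $\vx x$ and $\vx y$ are equal or adjacent.
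\end{enumerate}
\end{defn}

The mated-CRT map is admissible. So is $\cH$ for any walk with i.i.d.\ centered increments of finite variance and correlation $-\cos(\pi\gamma^2/4)$: normalize the coordinates and interpolate linearly. The FK graph is admissible for every $q\in(0,4)$. For (a), note that whether an order consumes a given earlier burger depends only on the part of the word from the one to the other.

\begin{thm}\label{thm-upper}
If $H$ is $\gamma$-admissible, then $\E[(\diam H[1,n])^p]\le n^{\alpha p+o(1)}$ for every $p\ge1$. Consequently $\diam H[1,n]\le n^{\alpha+o(1)}$ almost surely.
\end{thm}

\section{H\"older functions on a mating of trees}\label{sec-holder}

Call $f:[0,1]\to\R$ \emph{compatible} if $f(x)=f(y)$ for every chord with both ends in $[0,1]$. This section is devoted to the following result.

\begin{prop}\label{prop-rigid}
Almost surely, the following holds for every $s>1/d$ and every compatible $s$-H\"older function $f$. The set $f([0,1]\setminus\cK)$ is null, so $f$ is constant on each component of $[0,1]\setminus\cK$. If $s>\alpha$, then $f$ is constant.
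\end{prop}

The interval $[0,1]$ parametrizes a region of an LQG surface. We use the LQG metric to show that $f$ is locally constant in the interior of this region. We then reach the boundary by an induction which involves only the chords, so no estimate for the metric near the boundary is required.

\subsection{Inputs from Liouville quantum gravity}

Let $(\C,h,0,\infty)$ be a $\gamma$-quantum cone with area measure $\mu$. Let $\eta:\R\to\C$ be an independent space-filling SLE$_{16/\gamma^2}$ from $\infty$ to $\infty$, parametrized so that $\eta(0)=0$ and $\mu(\eta[x,y])=y-x$. We take $Z$ to be the normalized boundary length process of $\eta$. We use the following known facts, which hold almost surely.

\begin{enumerate}
\item[(F1)] We have $\eta(x)=\eta(y)$ if and only if $x$ and $y$ are joined by a finite chain of chords. The number of preimages of a point is bounded by a constant depending only on $\gamma$. See~\cite{DMS21} and~\cite[Section 6]{GHM20}.
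\item[(F2)] The LQG metric $D_h$ is a length metric which induces the Euclidean topology. It is locally determined by $h$ and is covariant under conformal changes of coordinates. Adding a continuous function $g$ to $h$ multiplies lengths locally by $e^{\xi g}$, where $\xi=\gamma/d$. See~\cite{GM21a,GM21b}.
\item[(F3)] The curve $\eta$ is locally H\"older continuous with respect to $D_h$, with every exponent less than $1/d$~\cite{GS24}.
\item[(F4)] For each compact $K$ and each $v>0$, every $D_h$-ball of small enough radius $r$ centered in $K$ has $\mu$-mass at most $r^{d-v}$~\cite[Theorem 1.1]{AFS20}.
\end{enumerate}

The law of the curve-decorated surface is invariant under re-centering at $\eta(t)$. It is also invariant under multiplying areas by $T$ and distances by $T^{1/d}$~\cite{DMS21}.

Fact (F4) is stated in~\cite{AFS20} for the whole-plane Gaussian free field (GFF). It transfers to the cone as follows. In the circle average embedding, $h$ agrees in law on the punctured unit disk with a whole-plane GFF plus a continuous function. Scale invariance then gives (F4) on $\C\setminus\{0\}$, and re-centering covers the origin.

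By an \emph{$\epsilon$-cell} we mean a set $\eta[(i-1)\epsilon,i\epsilon]$ with $i\in\Z$.

\begin{lem}\label{lem-cover}
Almost surely, the following holds for each compact $K$, each $u>0$ and all small enough $\epsilon$. Every path in $K$ of finite $D_h$-length $y$ meets at most $\epsilon^{-u}(1+\epsilon^{-1/d}y)$ of the $\epsilon$-cells.
\end{lem}

\begin{proof}
Cover the path by at most $1+\epsilon^{-1/d}y$ closed $D_h$-balls of radius $\epsilon^{1/d}$ centered on it. Fix a small $v>0$. The set $\eta^{-1}(K)$ is compact. So by (F3), a cell which meets the path inside one of these balls lies in the concentric ball of radius $\epsilon^{1/d-v}$. By (F4), the larger ball has mass at most $\epsilon^{(1/d-v)(d-v)}$, which is at most $\epsilon^{1-u}$ if $v$ is small enough. Cells have mass $\epsilon$ and overlap in sets of mass zero, so this ball contains at most $\epsilon^{-u}$ of them.
\end{proof}

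\subsection{Chains of chords}

A time $t$ is a \emph{left minimum} of $L$ if $L\ge L_t$ on $[t-\epsilon,t]$ for some $\epsilon>0$. Right minima, and the same notions for $R$, are defined likewise. Both coordinates are unbounded below in both time directions. Hence $t$ is a left (resp.\ right) minimum of $L$ exactly when it has an $L$-partner to its left (resp.\ right).

Let $\cN\subset[0,1]$ consist of $0$, $1$, and all times which are both a left minimum of some coordinate and a right minimum of some coordinate. The two coordinates may coincide, so $\cN$ contains the local minima of $L$ and $R$.

\begin{lem}\label{lem-N}
Almost surely $\cN$ has Hausdorff dimension zero.
\end{lem}

\begin{proof}
It suffices to treat those times for which both minima hold on windows of a fixed length $\epsilon$. Fix $v>0$ and an interval $[x,x+\delta]$. Outside an event whose probability decays faster than any power of $\delta$, the oscillation of $Z$ on this interval is at most $\delta^{1/2-v}$.

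If the interval then contains such a time, some coordinate of $Z_{x-\cdot}-Z_x$ stays above $-\delta^{1/2-v}$ for time $\epsilon/2$. The same holds for some coordinate of $Z_{x+\delta+\cdot}-Z_{x+\delta}$. These two events are independent and each has probability $O(\delta^{1/2-v})$. So the expected number of intervals of length $\delta$ needed to cover these times is $O(\delta^{-2v})$, and $v$ is arbitrary.
\end{proof}

A \emph{class} is an equivalence class for the relation on $[0,1]$ generated by the chords with both ends in $[0,1]$. Classes are finite by (F1). A class is \emph{regular} if it does not meet $\cN$.

Let $\mathcal B$ be the set of $t\in[0,1]$ which are joined by a chord to a time outside $(0,1)$. Equivalently, some coordinate attains its minimum over $[0,t]$, or over $[t,1]$, at $t$. Thus $\mathcal B$ is closed and contains $\cK$.

The \emph{depth} $k(t)$ is the least number of chords in $[0,1]$ needed to join $t$ to $\mathcal B$. We set $k(t)=\infty$ if the class of $t$ misses $\mathcal B$. The chords in $[0,1]$ form a compact set, so
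\begin{equation}\label{eqn-closed}
\{t:k(t)\le j\}\ \text{ is closed for every } j .
\end{equation}
By (F1), the finite values of $k$ are bounded, and
\begin{equation}\label{eqn-interior}
k(t)=\infty\quad\Longleftrightarrow\quad \eta(t)\in U:=\C\setminus\eta\big(\R\setminus(0,1)\big).
\end{equation}

\begin{lem}\label{lem-class}
A regular class which meets $\mathcal B$ can be listed as $t_0,\dots,t_m$ with $k(t_i)=i$. Moreover, either $m=0$ and $t_0\in\cK$, or there is a coordinate of which $t_m$ is neither a left nor a right minimum.
\end{lem}

\begin{proof}
Let $\cO$ be the class and let $t\in\cO$. Since $t\notin\cN$, all partners of $t$ lie on the same side of $t$. If $t$ has an $L$-partner in $[0,1]$, it has no other $L$-partner. Otherwise the nearer of the two would belong to $\cO$ and be a local minimum of $L$. The same is true for $R$.

Choose $t_0\in\cO\cap\mathcal B$ and a partner $t_{-1}\notin[0,1]$ of $t_0$, say an $L$-partner. The only possible partner of $t_0$ in $[0,1]$ is an $R$-partner $t_1$. The only possible further partner of $t_1$ in $[0,1]$ is an $L$-partner $t_2$, and so on. Thus $\cO=\{t_0,\dots,t_m\}$ is a path whose chords alternate between the two kinds.

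If $m=0$, then $t_0$ either has no $R$-partner, or has one outside $[0,1]$ on the same side as $t_{-1}$. In the second case $t_0\in\cK$. So the lemma holds when $m=0$.

Now let $m\ge1$. Then $t_1$ lies strictly between $t_{-1}$ and $t_0$. Suppose that $1\le i\le m$ and that $t_i$ lies strictly between $t_{i-2}$ and $t_{i-1}$. Say these last two times form an $L$-chord. Since $t_i$ is not a local minimum, we have $L_{t_i}>L_{t_{i-1}}$. An $L$-chord from $t_i$ points towards $t_{i-1}$, so it must end strictly between $t_i$ and $t_{i-1}$. The only $R$-partner of $t_i$ is $t_{i-1}$.

By induction, all partners of $t_1,\dots,t_m$ lie in $(0,1)$. So $t_0$ is the only point of $\cO$ in $\mathcal B$, which gives $k(t_i)=i$. Finally, $t_{m-1}$ is the only partner of $t_m$, and it is a partner for only one coordinate.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-rigid}}

Let $f$ be compatible and $s$-H\"older, with $s>1/d$.

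\medskip\noindent\textit{Step 1: times of infinite depth.}
The set $U$ in~\eqref{eqn-interior} is open, because $\eta$ is continuous and tends to infinity at both ends. By (F1), the preimages of a point of $U$ form a single class. Hence $f=F\circ\eta$ on $\eta^{-1}(U)$ for some $F:U\to\R$. The function $F$ is continuous, by compactness of $[0,1]$.

By (F2), each point of $U$ is joined to all nearby points by paths in $U$ of finite $D_h$-length. Let $P$ be such a path. By Lemma~\ref{lem-cover}, $\eta^{-1}(P)$ is covered by $\epsilon^{-1/d-o(1)}$ intervals of length $\epsilon$. Since $s>1/d$, the interval $F(P)=f(\eta^{-1}(P))$ is null, so it is a single point. Thus $F$ is locally constant and $f(\{k=\infty\})$ is countable. Together with Lemma~\ref{lem-N}, this shows that
\[
S:=f(\{k=\infty\})\cup f(\cN)
\]
is null. Note that $f(t)\in S$ whenever the class of $t$ is not regular.

\medskip\noindent\textit{Step 2: downward induction on the depth.}
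Let $j\ge0$ and assume that $f(\{k>j\})\subset S$. This holds for large $j$, since finite depths are bounded. We show that $f(t)\in S$ for each $t\notin\cK$ with $k(t)=j$.

We may assume that the class of $t$ is regular and contains no time of depth $j+1$. By Lemma~\ref{lem-class}, there is then a coordinate, say $L$, of which $t$ is neither a left nor a right minimum. For $a<L_t$, put
\[
x(a)=\sup\{x<t:L_x=a\},\qquad y(a)=\inf\{y>t:L_y=a\}.
\]
These two times form an $L$-chord, and both tend to $t$ as $a\uparrow L_t$. By~\eqref{eqn-closed}, there is $a_0<L_t$ such that for $a\in(a_0,L_t)$ both lie in $(0,1)$ and have depth at least $j$. On this interval define
\[
g(a)=f(x(a))=f(y(a)).
\]
The function $y$ is monotone, and its one-sided limits at $a$ are joined to $y(a)$ by $L$-chords. Hence $g$ is continuous.

We claim that $g(a)\in S$. This is clear if the class of $x(a)$ and $y(a)$ is not regular or misses $\mathcal B$. Otherwise, Lemma~\ref{lem-class} shows that $x(a)$ and $y(a)$ have different depths. One of them then has depth greater than $j$, and the induction hypothesis applies.

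A continuous function on an interval with values in a null set is constant. Therefore $f(t)=\lim_{a\uparrow L_t}g(a)\in S$.

\medskip\noindent\textit{Step 3: conclusion.}
Every time in $\cK$ has depth zero, so the induction runs down to $j=0$ and gives $f([0,1]\setminus\cK)\subset S$. If $s>\alpha$, then $s$ exceeds the Hausdorff dimension of $\cK$, so $f(\cK)$ is null as well. In that case the interval $f([0,1])$ is null, and $f$ is constant. \qed

\section{From H\"older functions to graph distances}\label{sec-compact}

In this section $H$ is $\gamma$-admissible. We first show that moment bounds at all smaller scales produce compatible H\"older limits. We then find scales at which such a limit is not zero. Choosing scales at which all smaller scales are controlled is a familiar device in tightness proofs for random metrics; see for example~\cite{DGZ23}.

For an interval of integers $I$, let $X(I)$ be one plus the diameter of the subgraph induced by $I$. Put $X_n=X(\{1,\dots,n\})$. Since consecutive integers are adjacent,
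\begin{equation}\label{eqn-subadd}
X(I\cup I')\le X(I)+X(I')\qquad\text{for consecutive intervals } I,I' .
\end{equation}

\begin{lem}\label{lem-tight}
Let $p>1$ and $0<s'<s-1/p$. Suppose that $n_j\to\infty$ and $a_j>0$ satisfy, for some constant $C$,
\begin{equation}\label{eqn-good}
\|X_{2^r}\|_p\le C\,(2^r/n_j)^s\,a_j\qquad\text{whenever } 1\le 2^r\le n_j .
\end{equation}
For $x,y\in[0,1]$, let $D_j(x,y)=a_j^{-1}\dist(\vx{n_jx},\vx{n_jy};H[1,n_j])$. Then every subsequence has a further subsequence along which $(n_j^{-1/2}\cZ_{n_j\cdot},D_j)$ converges in law, uniformly on $[0,1]$ and $[0,1]^2$, to a pair $(Z,D)$. Almost surely, $D$ is a pseudometric and each function $D(x,\cdot)$ is compatible and $s'$-H\"older.
\end{lem}

\begin{proof}
Let $K_j$ be the maximum of $X(I)/(a_j(|I|/n_j)^{s'})$ over the dyadic blocks $I=\{i2^r+1,\dots,(i+1)2^r\}$ contained in $[1,n_j]$. By stationarity and~\eqref{eqn-good},
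\[
\E[K_j^p]\le C^p\sum_{2^r\le n_j}(2^r/n_j)^{(s-s')p-1},
\]
which is bounded in $j$. Every interval is a disjoint union of dyadic blocks, with at most two of each size. So~\eqref{eqn-subadd} gives
\[
D_j(x,y)\le C'K_j\,(|x-y|+2/n_j)^{s'} .
\]
This proves the existence of subsequential limits and their H\"older continuity.

It remains to show that $D$ vanishes on chords. By the Skorokhod theorem we may assume that the convergence is almost sure. Note that $a_j\to\infty$, by~\eqref{eqn-good} with $r=0$. The local minima of $L$ have distinct values. So every $L$-chord with distinct ends is a concatenation of at most two chords $x<y$ with $L>L_x$ on $(x,y)$. Consider a chord of this last form in $[0,1]$, and fix $z\in(x,y)$.

Choose $a\in(L_x,L_z)$ which is not of the form $n_j^{-1/2}\cL_i$ with $i$ an integer. For large $j$, the excursion of $n_j^{-1/2}\cL_{n_j\cdot}$ above $a$ which straddles $z$ has endpoints $x_j\in(x,z)$ and $y_j\in(z,y)$. By Definition~\ref{def-adm}(c), $D_j(x_j,y_j)\le1/a_j$. Passing to limit points gives $x'\in[x,z]$ and $y'\in[z,y]$ with $L_{x'}=L_{y'}=a$ and $D(x',y')=0$. As $a\downarrow L_x$ we have $x'\to x$ and $y'\to y$, so $D(x,y)=0$. The same argument applies to $R$.
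\end{proof}

\begin{lem}\label{lem-record}
Let $s>0$ and $p>\max\{1,1/s\}$. If $\sup_n n^{-s}\|X_n\|_p=\infty$, then there are $n_j\to\infty$ and $a_j$ satisfying~\eqref{eqn-good}, with $a_j/n_j^s\to\infty$, such that every limit $D$ in Lemma~\ref{lem-tight} is non-zero with positive probability.
\end{lem}

\begin{proof}
By~\eqref{eqn-subadd}, the sequence $2^{-rs}\|X_{2^r}\|_p$ is also unbounded. Let $r_j$ be the indices at which it reaches a new maximum, and put $a_j=\|X_{2^{r_j}}\|_p$. Then $2^{-r_js}a_j\to\infty$ and
\begin{equation}\label{eqn-record}
\|X_{2^r}\|_p\le2^{-(r_j-r)s}a_j\qquad\text{for } r\le r_j .
\end{equation}
Let $M$ be a power of two, to be chosen, and put $n_j=2^{r_j}/M$ for large $j$. Then~\eqref{eqn-good} follows from~\eqref{eqn-record}.

By~\eqref{eqn-subadd} and Definition~\ref{def-adm}(a), $X_{2^{r_j}}$ is at most a sum of $M$ independent copies of $X_{n_j}$. Rosenthal's inequality for non-negative variables~\cite{Ros70} gives
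\[
a_j\le C_p\big(M\,\E[X_{n_j}]+M^{1/p}\|X_{n_j}\|_p\big)\le C_pM\,\E[X_{n_j}]+C_pM^{1/p-s}a_j .
\]
Choose $M$ with $C_pM^{1/p-s}\le1/2$. Then $X_{n_j}/a_j$ has mean at least $(2C_pM)^{-1}$ and is bounded in $L^p$. Since $\max D_j=(X_{n_j}-1)/a_j$, every limit satisfies $\E[\max D]>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
Let $s>s'>\alpha$, and let $p>1$ be large enough that $s'<s-1/p$. Suppose that $n^{-s}\|X_n\|_p$ is unbounded. By Lemmas~\ref{lem-tight} and~\ref{lem-record}, with positive probability $D(0,\cdot)$ is a non-constant compatible $s'$-H\"older function. This contradicts Proposition~\ref{prop-rigid}. Hence $\|X_n\|_p=O(n^s)$ for all large $p$, and therefore for all $p\ge1$. The almost sure bound follows from Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\section{The scaling limit above pure gravity}\label{sec-thin}

Throughout this section $H=\cG$ and $\gamma>\sqrt{8/3}$, so that $\alpha=\beta>1/d$. We show that the distance accumulated in one unit of local time on $\cC$ has finite mean. A law of large numbers then identifies the limits in Lemma~\ref{lem-tight} at the cut times, and Proposition~\ref{prop-rigid} identifies them everywhere else.

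\subsection{Crossing a bead}

An \emph{excursion interval} is the closure $J=[a,b]$ of a component of $[0,\infty)\setminus\cC$. The increments of $Z$ over these intervals, indexed by local time, form a Poisson point process. Its intensity $\nu$ satisfies $\nu(|J|\ge x)=Cx^{-\beta}$.

We need one more fact from~\cite{DMS21}; see~\cite[Section 2]{AHS23} for the description of the field used here.

\begin{enumerate}
\item[(F5)] The surface parametrized by $\eta[0,\infty)$ is a quantum wedge of weight $2-\gamma^2/2$. Its \emph{beads} (the components of its interior) are filled in order, one in each excursion interval, and they form a Poisson point process of quantum surfaces. Under the intensity measure $\mathcal M$, a bead is the strip $\R\times(0,\pi)$ with the field
\[
\mathbf c+Y_{\operatorname{Re}z}+h^\dagger .
\]
Here $\mathbf c$ is sampled from a constant multiple of $e^{-\gamma\beta\mathbf c}\,d\mathbf c$. The processes $(Y_t)_{t\ge0}$ and $(Y_{-t})_{t\ge0}$ are Brownian motions of variance $2$ and drift $-\gamma\beta$, conditioned to stay negative. The field $h^\dagger$ is the lateral part of a free-boundary GFF, and all of these are independent. In each bead, $\eta$ is a chordal space-filling curve from $-\infty$ to $+\infty$.
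\end{enumerate}

Let $\mathsf L$ be the infimum of the LQG lengths of paths in the open bead from $-\infty$ to $+\infty$.

\begin{lem}\label{lem-length}
There is $C<\infty$ such that $\mathcal M(\mathsf L>y)\le Cy^{-\beta d}$ for all $y>0$.
\end{lem}

\begin{proof}
For $j\in\Z$, let $Q_j$ be the open square of side length $2$ centered at $j+i\pi/2$. Let $A_j$ be the $D_{h^\dagger}$-distance within $Q_j$ between the two points $j\pm1/2+i\pi/2$. By (F2), $\mathsf L\le e^{\xi\mathbf c}A$, where
\[
A=\sum_{j\in\Z}A_j\exp\Big(\xi\max_{[j-1,j+1]}Y\Big).
\]

For the whole-plane GFF, the internal diameter of a square has finite moments of every positive order less than $4d/\gamma^2$~\cite[Proposition 3.10]{DFGPS20}. On $\overline{Q_0}$, we can couple $h^\dagger$ with this field so that the difference is a continuous Gaussian function. The supremum of such a function has all exponential moments. Since $1<\beta d<4d/\gamma^2$, H\"older's inequality gives $A_0\in L^{\beta d}$.

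The $A_j$ are identically distributed and independent of $Y$. The process $Y$ is non-positive and is dominated on each side by a Brownian motion with negative drift. So the $L^{\beta d}$ norm of the exponential factor decays exponentially in $|j|$. Hence $A\in L^{\beta d}$. Integrating over $\mathbf c$ and using $\gamma/\xi=d$ gives
\[
\mathcal M(e^{\xi\mathbf c}A>y)=C\,\E[A^{\beta d}]\,y^{-\beta d}. \qedhere
\]
\end{proof}

For an excursion interval $J=[a,b]$, let $N(J)$ be the least $m$ for which there are closed intervals $I_1,\dots,I_m\subset J$ of length at most one such that $a\in I_1$, $b\in I_m$, and a chord joins $I_i$ to $I_{i+1}$ for each $i<m$. This depends only on the increments of $Z$ over $J$, and $N(J)\le|J|+1$.

\begin{lem}\label{lem-mean}
We have $\int_{\{|J|\ge1\}}N\,d\nu<\infty$.
\end{lem}

\begin{proof}
Let $x$ be large, and let $\nu_x$ be the restriction of $\nu$ to $\{x\le|J|<2x\}$.

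\medskip\noindent\textit{Step 1: a crude bound.} We claim that for every $u>0$,
\begin{equation}\label{eqn-crude}
\nu_x(N>x^{\beta+u})=O(x^{-2}).
\end{equation}
The first excursion of length at least $x$ has law $\nu(\,\cdot\mid|J|\ge x)$ and is independent of its starting time. By scaling, it starts before time $x$ with a positive probability which does not depend on $x$. If it does so, and has length less than $2x$, then it lies in $[0,3x]$. Moreover $N(J)\le X(I)+2$, where $I=\{i:[i-1,i]\subset J\}$. Theorem~\ref{thm-upper} with $p$ large and a union bound over the $O(x^2)$ possible intervals $I$ now give~\eqref{eqn-crude}.

\medskip\noindent\textit{Step 2: most beads are crossed faster.} Fix $1/d<s'<s<\beta$. We claim that for some $v>0$,
\begin{equation}\label{eqn-fine}
\nu_x(N>x^s)=O(x^{-\beta-v}).
\end{equation}

Let $P$ be a path from $-\infty$ to $+\infty$ in the open bead filled during $J=[a,b]$. All preimages of points of $P$ lie in $J$, because the images of disjoint time intervals overlap in mass zero. Consider the pieces $[i-1,i]\cap J$ whose images meet $P$. Since $P$ is connected, (F1) shows that these pieces are connected to one another by chords. They include the first and last pieces of $J$, because $\eta^{-1}(P)$ accumulates at $a$ and at $b$. So $N(J)$ is at most the number of $1$-cells which meet $P$.

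Put $T=x^2$. Apply Lemma~\ref{lem-cover} with $K=\eta[0,1]$, $\epsilon=1/T$ and $u<(s-s')/2$, and rescale. We find that, with probability tending to one, every excursion interval in $[0,T]$ with $N>x^s$ has $\mathsf L>x^{s'}$.

By scaling, we can choose constants $\delta>0$ and $K_1<\infty$ such that each of the following events has probability at least $0.9$.
\begin{itemize}
\item All excursions with local time at most $\delta T^\beta$ lie in $[0,T]$.
\item All beads filled during $[0,T]$ have index at most $K_1T^\beta$ in the Poisson process of (F5).
\end{itemize}
By Lemma~\ref{lem-length} and Markov's inequality, there is $K_2$ such that, with probability at least $0.9$, at most $K_2T^\beta x^{-s'\beta d}$ beads of index at most $K_1T^\beta$ have $\mathsf L>x^{s'}$.

The number of excursions with local time at most $\delta T^\beta$, length in $[x,2x)$ and $N>x^s$ is Poisson with mean $\lambda=\delta T^\beta\nu_x(N>x^s)$. We have shown that, for large $x$, it is at most $K_2T^\beta x^{-s'\beta d}$ with probability greater than $1/2$. Its median is at least $\lambda-1$, so
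\[
\nu_x(N>x^s)\le\delta^{-1}\big(x^{-2\beta}+K_2x^{-s'\beta d}\big).
\]
Since $s'd>1$, this proves~\eqref{eqn-fine}.

\medskip\noindent\textit{Step 3: summation.} Using~\eqref{eqn-fine}, and~\eqref{eqn-crude} with $u=v/2$, we get
\[
\int N\,d\nu_x=O\big(x^{s-\beta}+x^{-v/2}+x^{-1}\big).
\]
This is summable over $x=1,2,4,\dots$.
\end{proof}

\subsection{Distances between cut times}

For each integer $k\ge1$, $\tau_k$ is a stopping time and is almost surely not an integer. Both coordinates of $Z$ are at their running minima at time $\tau_k$, and they go lower immediately afterwards. So there is no chord with $0\le x<\tau_k<y$. It follows that the vertex $\vx{\tau_k}$ separates the smaller vertices of $\cG^+$ from the larger ones.

For $k\ge0$, let $W_k$ be the distance from $\vx{\tau_k}$ to $\vx{\tau_{k+1}}$ using only edges which come from chords in $[\tau_k,\tau_{k+1}]$. Then
\begin{equation}\label{eqn-additive}
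\dist\big(\vx{\tau_k},\vx{\tau_l};\cG[1,n]\big)=W_k+\dots+W_{l-1}\qquad\text{whenever } k<l \text{ and } \tau_l\le n .
\end{equation}

\begin{lem}\label{lem-lln}
There is a constant $c\in(0,\infty)$ such that $k^{-1}(W_0+\dots+W_{k-1})\to c$ almost surely.
\end{lem}

\begin{proof}
Let $\zeta_k$ be the path of increments of $Z$ over $[\tau_k,\tau_{k+1}]$. The $\zeta_k$ are i.i.d., and $W_k$ is a fixed function of the pair $(\tau_k\bmod1,\zeta_k)$. These pairs form a Markov chain. The density of $\tau_1$ is continuous and positive on $(0,\infty)$, so the density of $\tau_1\bmod1$ is bounded below. The chain therefore satisfies Doeblin's condition. In its invariant law, the first entry is uniform and independent of the second.

We can cross each excursion interval of length at least one using the chain which defines $N$, and move between consecutive integers elsewhere. This gives
\[
W_k\le2+\sum_{|J|<1}|J|+\sum_{|J|\ge1}\big(3N(J)+2\big),
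\]
where the sums run over the excursion intervals in $[\tau_k,\tau_{k+1}]$. The right side depends only on $\zeta_k$. It has finite mean, by Lemma~\ref{lem-mean} and since $\beta<1$. The ergodic theorem for Markov chains gives a finite deterministic limit $c$. It is positive because $W_k\ge1$ whenever $\tau_{k+1}-\tau_k>1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-limit}}

For $x\in[0,1]$, let $\ell'_x$ be the local time of $\cC'$ in $[x,1]$, defined by applying the construction of $\ell$ to $Z_{1-\cdot}-Z_1$. Put $\psi(x)=\ell_x-\ell'_x$. This function is continuous and non-decreasing, and its range is a segment of length $\Lambda:=\ell_1+\ell'_0$.

\medskip\noindent\textit{Step 1: identification of limits.}
Fix $s'\in(1/d,\beta)$, and let $p$ be large enough that $s'<\beta-1/p$. Suppose that~\eqref{eqn-good} holds with $s=\beta$, and that $n_j^\beta/a_j\to\theta\in[0,\infty)$. We claim that every limit in Lemma~\ref{lem-tight} satisfies
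\begin{equation}\label{eqn-identify}
D(x,y)=c\,\theta\,|\psi(x)-\psi(y)|\qquad\text{for all } x,y\in[0,1].
\end{equation}

The inverse local time of $n^{-1/2}Z_{n\cdot}$ is $u\mapsto n^{-1}\tau_{n^\beta u}$, and the joint law of these two processes does not depend on $n$. For fixed $u$, replacing $n^\beta u$ by its integer part changes the inverse local time by a quantity which tends to zero in probability. So~\eqref{eqn-additive} and Lemma~\ref{lem-lln} give $D(\tau_u,\tau_v)=c\theta|u-v|$ for all rational $u,v$ with $\tau_u,\tau_v<1$. These times are dense in $\cC\cap[0,1]$, so~\eqref{eqn-identify} holds on that set. By time reversal it also holds on $\cC'$.

Let $\sigma=\max(\cC\cap[0,1])$ and $\sigma'=\min\cC'$. The unique time at which $L$ attains its minimum over $[0,1]$ is at least $\sigma$ and at most $\sigma'$, so $\sigma\le\sigma'$. By Proposition~\ref{prop-rigid}, $D$ vanishes on the closure of each component of $[0,1]\setminus\cK$, and in particular on $[\sigma,\sigma']$. The function $\psi$ is constant on each of these closures. It therefore remains only to treat $x\in\cC$ and $y\in\cC'$.

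For such $x$ and $y$, the triangle inequality gives
\[
D(x,y)\le D(x,\sigma)+D(\sigma',y)=c\,\theta\,|\psi(x)-\psi(y)| .
\]
Conversely, consider a path in $\cG[1,n]$ from one of the forward separating vertices to one of the backward ones. It passes through all the separating vertices in between, in order. So its length is at least the corresponding forward sum in~\eqref{eqn-additive} plus the corresponding backward sum. In the limit this gives the reverse inequality, and~\eqref{eqn-identify} follows.

\medskip\noindent\textit{Step 2: convergence.}
Suppose that $n^{-\beta}\|X_n\|_p$ is unbounded. Then Lemma~\ref{lem-record} gives a sequence with $\theta=0$ whose limit is non-zero with positive probability, contrary to~\eqref{eqn-identify}. Hence $\|X_n\|_p=O(n^\beta)$ for all large $p$.

It follows that~\eqref{eqn-good} holds along the full sequence of integers, with $a_n=cn^\beta$. By Lemma~\ref{lem-tight} and~\eqref{eqn-identify}, the rescaled distances converge in law, uniformly on $[0,1]^2$, to $|\psi(x)-\psi(y)|$. This implies Gromov--Hausdorff convergence to $[0,\Lambda]$. The $L^p$ bounds give convergence of all moments of the diameter.

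\medskip\noindent\textit{Step 3: the law of $\Lambda$.}
The inverse of a stable subordinator has moments $\E[\ell_x^a]=a!\,x^{a\beta}/\Gamma(1+a\beta)$. On the event $\{\tau_u<1\}$ we have $\cC'\subset[\tau_u,1]$. By the strong Markov property and time reversal, the conditional law of $\ell'_0$ given $\tau_u=x<1$ is therefore the law of $\ell_{1-x}$. Writing $\ell_1^a=\int_0^\infty au^{a-1}\mathbf 1_{\{\tau_u<1\}}\,du$, we obtain for integers $a\ge1$ and $b\ge0$ that
\[
\E\big[\ell_1^a(\ell'_0)^b\big]=\int_0^1\frac{a!\,x^{a\beta-1}}{\Gamma(a\beta)}\cdot\frac{b!\,(1-x)^{b\beta}}{\Gamma(1+b\beta)}\,dx=\frac{a!\,b!}{\Gamma(1+(a+b)\beta)} .
\]
The final expression is also correct for $a=0$. The binomial theorem now gives $\E[\Lambda^k]=(k+1)!/\Gamma(1+k\beta)$. The moment generating function of $\Lambda$ is finite everywhere, so these moments determine its law. \qed

\section{Proofs of the exponent theorems}\label{sec-exponents}

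For any admissible $H$, the ball in $H^+$ of radius $\diam H[1,n]$ contains $\{1,\dots,n\}$. So Theorem~\ref{thm-upper} gives $\#B_r(H^+)\ge r^{1/\alpha-o(1)}$ almost surely. For the same reason, the bound
\begin{equation}\label{eqn-volume}
\#B_r(H^+)\le r^{1/\alpha+o(1)}\qquad\text{almost surely}
\end{equation}
implies that $\diam H[1,n]\ge n^{\alpha-o(1)}$. To prove both statements of~\eqref{eqn-as} for $H$, it therefore suffices to check~\eqref{eqn-volume}.

\begin{proof}[Proof of Theorem~\ref{thm-chi}]
If $\gamma\le\sqrt{8/3}$, then $1/\alpha=d$. The ball $B_r(\cG^+)$ is contained in the corresponding ball of $\cG$, so~\eqref{eqn-volume} follows from~\cite[Theorem 1.6]{DG20}.

If $\gamma>\sqrt{8/3}$, then~\eqref{eqn-additive} and Lemma~\ref{lem-lln} show that $B_r(\cG^+)\subset[1,\vx{\tau_k}]$ for large $r$, where $k=\lceil2r/c\rceil$. Since $\tau_k=k^{1/\beta+o(1)}$ almost surely,~\eqref{eqn-volume} holds in this case too.

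This proves~\eqref{eqn-as}, which implies $\chi\ge\alpha$. Theorem~\ref{thm-upper} gives $\chi\le\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-maps}]
By~\cite[Theorems 1.5 and 2.1]{GHS20}, each of $M_n$ and $\cH[-n,n]$ can be coupled with $\cG[-n,n]$ so that, with probability tending to one, the diameters agree up to a power of $\log n$. The first two assertions therefore follow from Theorem~\ref{thm-chi}. For the first, note that all of the maps $M_n$ have $\gamma\le\sqrt{8/3}$.

For the third, $q>1$ means that $\gamma>\sqrt{8/3}$, so $\alpha=\beta$. Call $m\ge1$ a \emph{renewal time} if every burger produced in $[1,m]$ is consumed in $[1,m]$. If $m$ is a renewal time, then $m'>m$ is one exactly when the letters in $[m+1,m']$ have the same property. So these times form a renewal process $T_1<T_2<\cdots$.

By~\cite[Section 5]{GMS19}, the probability that $m$ is a renewal time is regularly varying in $m$ with index $-2/\gamma^2=\beta-1$. Karamata's theorem then shows that $1-\E[e^{-\lambda T_1}]$ is regularly varying at zero with index $\beta$. Hence $T_1$ has finite moments of all positive orders less than $\beta$, and $T_k\le k^{1/\beta+o(1)}$ almost surely.

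If $m$ is a renewal time, the only edge of $\cH^+$ which leaves $[1,m]$ is $\{m,m+1\}$. Therefore $B_r(\cH^+)\subset[1,T_{r+1}]$ for integers $r$, which gives~\eqref{eqn-volume}.
\end{proof}

\section{Open questions}\label{sec-questions}

At $\gamma=\sqrt{8/3}$ we have $\beta d=1$, so the tail in Lemma~\ref{lem-length} just fails to be integrable. This suggests a logarithmic correction, which we have not proved.

\begin{ques}
For $\gamma=\sqrt{8/3}$, do $\cG[1,n]$ and the pieces $M_n$ of the percolated UIPT converge to a segment when distances are divided by $n^{1/4}\log n$?
\end{ques}

Below the transition, Theorem~\ref{thm-chi} is consistent with a two-dimensional limit.

\begin{ques}
For $\gamma<\sqrt{8/3}$, does $\cG[1,n]$ converge after rescaling to $\eta[0,1]$ equipped with its internal LQG metric?
\end{ques}

Our proof of Lemma~\ref{lem-mean} uses the exact coupling of the mated-CRT map with LQG.

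\begin{ques}
Does Theorem~\ref{thm-limit} hold for the FK graphs with $q\in(1,4)$, with the same law for $\Lambda$?
\end{ques}

\end{document}
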